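\documentclass{article}
\usepackage{amssymb,amsmath}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cX{\mathcal X}
\def\bL{\mathbf L}
\def\Re{{\rm Re}\,}
\def\tv{\widetilde v}
\def\cqfd{\hfill$\Box$}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{A complete embedded minimal surface in a slab}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
We construct a complete, embedded minimal surface in $\R^3$ whose Gaussian
curvature $K$ is unbounded in a bounded region of space. It lies between two
parallel planes and is not proper. The same construction gives properly embedded
minimal surfaces whose curvature and area grow as fast as one wishes.

\medskip

The first complete embedded minimal surface with unbounded curvature is due to
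Traizet \cite{T2}. His example is proper, so its curvature is bounded on bounded
sets, and his construction does not control how far out the points of large
curvature are. A connected, complete, embedded minimal surface in $\R^3$ is in fact
known to be proper in each of the following cases:
\begin{enumerate}
\item {\em Bounded curvature} (Rosenberg \cite{Ro}), or more generally
{\em positive injectivity radius} (Meeks and Rosenberg \cite{MR}).
\item {\em Finite topology} (Colding and Minicozzi \cite{CM}).
\item {\em Finite genus and countably many ends} (Meeks, P\'erez and Ros \cite{MPR}).
\end{enumerate}
Whether it is always proper is one form of the embedded Calabi--Yau problem.
Counterexamples of infinite genus have been conjectured by Mart\'{\i}n, Meeks,
Nadirashvili, P\'erez and Ros, see \cite{MP}. Aryan and McWeeney \cite{AM} recently
constructed non-proper embedded examples in $\R^{n+1}$ for $n\geq3$, and asked for
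one in $\R^3$. To our knowledge none was known. We prove

\begin{theorem}\label{th1}
There exists a connected, complete, embedded minimal surface $M\subset\R^3$ which is
contained in an open slab and is not proper. Its closure is the union of $M$ and the
two planes bounding the slab, and $K$ is unbounded in every neighborhood of every
point of these planes. It is doubly periodic and has infinite genus and one end.
\end{theorem}

Among proper surfaces, we obtain the following quantitative form of unbounded
curvature.

\begin{theorem}\label{th2}
Let $f:[0,\infty)\to[0,\infty)$ be any increasing function. There exists a connected,
properly embedded, doubly periodic minimal surface $M\subset\R^3$, with infinite
genus and one end, such that for all $x\in\R^3$ with $|x_3|$ large enough,
$$\sup_{M\cap B(x,1)}|K|\geq f(|x_3|)\qquad\mbox{and}\qquad
{\rm Area}(M\cap B(x,1))\geq f(|x_3|).$$
\end{theorem}

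The difficulty in both theorems is embeddedness. Complete non-flat minimal
immersions into a slab and into a ball were found by Jorge and Xavier \cite{JX} and
by Nadirashvili \cite{Na}. Colding, Mart\'{\i}n and Minicozzi \cite{CMM} constructed
proper minimal surfaces with very fast area growth which are immersed in $\R^3$ or
embedded in $\R^4$. We do not decide whether a complete embedded minimal surface can
be bounded. Unlike the example of \cite{T2}, our surfaces have no limit end.

\medskip

Here is the idea. We stack horizontal planes and join consecutive ones by doubly
periodic arrays of catenoidal necks. As in \cite{T2}, the necks shrink because more
and more of them share the vertical flux. In the $j$-th stage of the stack, each layer
has about $2^j$ necks per period, of size about $2^{-j}$. Its height is of order
$j2^{-j}$. But a path on the surface which crosses the layer has to go from one neck
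to another, and this takes a length of order $2^{-j/2}$. With about $2^{j/2}$ layers in
stage $j$, the total height is finite and the surface is complete. With many more
layers, it is proper.

The number of necks per layer is unbounded, so we need a balanced configuration
which is non-degenerate uniformly in this number. We arrange the necks in long
chains, as in a very slanted Riemann example, and let the chains split and merge so
as to form a grid. The linearized balancing equations then behave like the Laplacian of
this grid.

\medskip

The balancing condition, and the use of polynomials to solve it, come from Traizet
\cite{T1}; see also \cite{GLWY}. The constructions closest to ours are those of
Morabito and Traizet \cite{MT}, who concatenate finite blocks of necks between
infinitely many planes, and of Chen and Traizet \cite{CT}, who stack infinitely many
tori. In both, the number of necks per layer is bounded. We glue by matching Cauchy
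data, in the manner of Mazzeo and Pacard \cite{MaP}, and we remove the last
obstruction by a flux argument, as in the work of Kapouleas (see \cite{KY}).

\section{Main result}
We identify $\R^3$ with $\C\times\R$ and write $a_j=2^{-j/2}$. Our surfaces are made
of {\em sheets}, indexed by $h\in\Z+\frac12$, and of {\em necks}. The necks of
{\em level} $k\in\Z$ join the sheets $k-\frac12$ and $k+\frac12$. Given positive
integers $L$ and $(n_j)_{j\geq0}$, let $k_j=L(n_0+\cdots+n_{j-1})$. We say that the
sheet $h$ belongs to {\em stage} $j$ if $k_j<|h|<k_{j+1}$.

\begin{theorem}\label{th3}
Let $\Gamma\subset\C$ be a lattice. There exist an integer $L$ and positive constants
$A,c,C,t_0$ with the following property. For any odd integers $n_j\geq A2^{j/2}$ and
any $0<t<t_0$, there exist a connected, complete, embedded, $\Gamma$-periodic minimal
surface $M$ with infinite genus and one end, and real numbers $z_h$ with $z_{1/2}=0$,
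such that, $j$ being the stage of $h$:
\begin{enumerate}
\item $c\,g_j\leq z_{h+1}-z_h\leq Cg_j$, where $g_j=t\,2^{-j}(j+|\log t|)$.
\item $M$ is properly embedded in the region $\inf z_h<x_3<\sup z_h$.
\item $M$ contains disjoint sheets $S_h$, and $|x_3-z_h|\leq Cta_j$ on $S_h$. Each
$S_h$ is a graph over $\C$ minus a family of disks of radius at most $a_j/100$. These
disks remain disjoint when their radii are doubled.
\item Every point of $S_h$ is within distance $Ca_j$ of a point of $M$ where
$|K|\geq c\,4^jt^{-2}$.
\end{enumerate}
\end{theorem}
The proof is in section \ref{sec-construction}. It uses the configurations
constructed in section \ref{sec-blocks}.

\section{Proof of Theorems \ref{th1} and \ref{th2}}
Fix $\Gamma$ and $t$. For Theorem \ref{th1}, let $n_j$ be the smallest odd integer not
less than $A2^{j/2}$. Then $\sum n_jg_j<\infty$, so the region in point 2 is a slab. By
points 3 and 4, each point of its boundary is a limit of points of $M$ at which
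$|K|\to\infty$. In particular $M$ is not closed, hence not proper.\cqfd

\medskip

For Theorem \ref{th2}, we modify this choice along a sequence $j_1<j_2<\cdots$, taking
for $n_{j_m}$ the smallest odd integer not less than $1/g_{j_m}$. This is allowed if
$j_1$ is large. Each modified stage has height between two positive constants, and the
other stages have bounded total height. These bounds do not depend on the sequence
$(j_m)$. Hence $z_h\to\pm\infty$ as $h\to\pm\infty$, so $M$ is proper, and there is
$C_1$ independent of $(j_m)$ such that $|z_h|\leq C_1m$ for all sheets of stage at most
$j_m$.

Suppose that $C_1m+1<|x_3|\leq C_1(m+1)+1$. If $j_1$ is large, at least $c'/g_{j_m}$
sheets satisfy $|z_h-x_3|\leq\frac14$, where $c'>0$ is a constant, and all have stage
larger than $j_m$. By point 3, each has area at least $\frac12$ in $B(x,1)$. By point
4, this ball contains a point where $|K|\geq c\,4^{j_m}t^{-2}$. It remains to choose
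$j_m$ so large that both lower bounds exceed $f(C_1(m+1)+1)$.\cqfd

\section{Non-degenerate blocks}\label{sec-blocks}
\subsection{Balanced configurations}
In this section, a {\em level} is a doubly periodic discrete subset of $\C$ whose
points $p$ all carry the same weight $q_p>0$. A {\em sheet} is a pair of disjoint
levels, lower and upper, with a common lattice of periods and the same total weight
per period. Its points have {\em charge} $e_p=q_p$ on the lower level and $e_p=-q_p$
on the upper level. Its {\em potential} $U$ is the periodic solution of
$\Delta U=2\pi\sum e_p\delta_p$, which is unique up to a constant. Near $p$ we write
$$U=e_p\log|z-p|+R_p .$$
A level lying between two sheets is {\em balanced} if
\begin{equation}\label{eq-balance}
\nabla R_p^+(p)=\nabla R_p^-(p)
\end{equation}
at each of its points, where $+$ refers to the sheet above and $-$ to the sheet below.

Let $G\sim\log|z|$ be the Green function of the period torus. The {\em energy} of a
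sheet is $\sum e_pe_{p'}G(p-p')$, summed over the unordered pairs of distinct points
in the torus. Its gradient with respect to $p$ is $e_p\nabla R_p(p)$. So
\eqref{eq-balance} says that the sum of the energies is critical with respect to $p$.

\subsection{Junctions}
A {\em junction} consists of $m$ {\em chains} $(x^a_k)_{k\geq0}$ in $\C$,
$1\leq a\leq m$, which start from the same center $x_0$. The {\em steps} are
$\delta_k^a=x^a_{k+1}-x^a_k$. We require that $|\delta^a_k|$ lies between two positive
constants and that, for $a\neq b$ and $k\geq1$, the sets $\{x_k^a,x_{k+1}^a\}$ and
$\{x_k^b,x_{k+1}^b\}$ are at distance at least $ck$. Give charge $1$ to the points
$x^a_k$ and $-1$ to the points $x^a_{k+1}$, the center counting as one point of charge
$m$, and let
$$\Phi_k=\sum e_pe_{p'}\log(p-p'),$$
summed over the unordered pairs of these points. The branch of the logarithm will not
matter. The junction is {\em balanced} if
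$\partial(\Phi_{k-1}+\Phi_k)/\partial x_k^a=0$ for all $k\geq1$ and all $a$.

We measure a displacement $v=(v^a_k)$, with $v_0^a=v_0$, by
$$\cD(v)=\sum_{a,k}|v^a_{k+1}-v^a_k|^2 .$$
Write $\Phi_k=-\sum_a\log\delta_k^a+I_k$. For $k\geq1$ we have, up to a constant,
\begin{equation}\label{eq-I}
I_k=\sum_{a<b}\log\left(1+\frac{\delta^a_k\delta^b_k}
{(x_k^a-x_k^b-\delta^b_k)(x_k^a-x_k^b+\delta^a_k)}\right).
\end{equation}
Regard each term as a function of the two steps and of $x^a_k-x^b_k$. A derivative
which has order $n$ in the last variable is $O(k^{-2-n})$. Since
$|v^a_k-v^b_k|^2\leq2k\cD(v)$, we obtain, for the norm $\cD^{1/2}$ and on a small ball
around the junction,
\begin{equation}\label{eq-tail}
\|I_k'\|+\|I_k''\|+\|I_k'''\|\leq C(k+1)^{-2}.
\end{equation}
So the complex bilinear form $B=\sum_k\Phi_k''$ is bounded and is a Lipschitz function
of the junction. Moreover $B(v,v)$ is the sum of
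$\sum(v^a_{k+1}-v_k^a)^2/(\delta^a_k)^2$ and of a compact form.

\begin{proposition}\label{prop-junction}
There exists $\kappa_0>0$ with the following property. Let $d_1,d_2\in\C^*$ satisfy
\begin{equation}\label{eq-sector}
|\arg d_1|\leq\pi/6,\qquad|\arg d_2|\leq\pi/6,\qquad|d_1|\leq\kappa_0|d_2|.
\end{equation}
Then there is a balanced junction with four chains $\pm x_k^1,\pm x_k^2$ such that
$x_k^i=kd_i+O(1)$ and $\delta_k^i=d_i+O(k^{-2})$. For $i=1,2$, the junction with two
chains $\pm d_i\sqrt{k(k+1)}$ is balanced too. These three junctions satisfy
$\Re B(v,\overline v)\geq c\,\cD(v)$ for some $c>0$.
\end{proposition}
This is proved in appendix \ref{appA}.

\subsection{Construction of a block}
Fix $d_1,d_2$ satisfying \eqref{eq-sector} and independent over $\R$. Let $L$ be a
large multiple of $6$. In the rest of section \ref{sec-blocks}, constants may depend on
$d_1,d_2$ but not on $L$. Let $\Gamma^L=2L(\Z d_1+\Z d_2)$. A {\em block} is given by
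points $x^i_k$, $i=1,2$, $0\leq k\leq L$, with $x_0^i=0$ and $x_L^i=Ld_i$. Its levels
are
$$\begin{array}{ll}
P_0=\Gamma^L&\mbox{with weight }4,\\
P_k=\{\pm x^1_k,\pm x^2_k\}+\Gamma^L&\mbox{with weight $1$, for }0<k<L,\\
P_L=\{Ld_1,Ld_2\}+\Gamma^L&\mbox{with weight }2.
\end{array}$$
Joining consecutive points of each chain gives a connected graph, namely a square grid
with each side subdivided into $2L$ edges. For a displacement $v$ of the vertices which
is periodic under a sublattice $\Gamma'\subset\Gamma^L$, let $\cD(v)$ be the sum of
$|v_p-v_{p'}|^2$ over the edges modulo $\Gamma'$.

We start with an approximate block. For $k\leq L/3$, take the points $x^i_k$ of
proposition \ref{prop-junction}. For $k\geq2L/3$, take
$$x^i_k=Ld_i-d_i\sqrt{(L-k)(L-k+1)}.$$
Interpolate affinely in between, where the steps are then $d_i+O(1/L)$. Cutting the
graph at level $L/2$ divides it into truncated junctions, with four chains at each point
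of $P_0$ and two chains at each point of $P_L$. Each is at distance $O(L^{-1/2})$, for
the norm $\cD^{1/2}$, from a truncation of one of the junctions of proposition
\ref{prop-junction}.

The points of a sheet which belong to the same truncated junction form a
{\em cluster} $\mathfrak c$. It has total charge zero. Let $\Phi_{\mathfrak c}$ be the
corresponding function $\Phi_k$, and let $B_L=\sum\Phi_{\mathfrak c}''$, summed over all
sheets and all clusters modulo $\Gamma'$. On each truncated junction, extend $v$ by a
constant along each chain. Proposition \ref{prop-junction} and \eqref{eq-tail} then
give, for $L$ large,
\begin{equation}\label{eq-BL}
\Re B_L(v,\overline v)\geq c\,\cD(v),
\end{equation}
with $c$ independent of $L$ and $\Gamma'$. This remains true for any block at distance
$O(L^{-1/2})$ from the approximate one.

After division by $L$, the clusters of a sheet lie close to the translates by
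$2\Z d_1+2\Z d_2$ of the cross
$[-\frac{d_1}2,\frac{d_1}2]\cup[-\frac{d_2}2,\frac{d_2}2]$ in the first half of the
block, and of the segments $[\frac{d_i}2,\frac{3d_i}2]$ in the second half. In each half
these compact sets are disjoint. Dilating fixed choices by $L$, we obtain for each sheet:
\begin{itemize}
\item smooth connected neighborhoods $O_{\mathfrak c}$ of the clusters, with disjoint
closures;
\item cutoff functions $\chi_{\mathfrak c}$ with compact support in $O_{\mathfrak c}$,
equal to $1$ within distance $cL$ of the cluster;
\item a partition of unity $\zeta_{\mathfrak c}$, with supports of diameter $O(L)$, such
that $\zeta_{\mathfrak c}=1$ on $O_{\mathfrak c}$.
\end{itemize}
All choices, here and below, are invariant under $\Gamma^L$ and $z\mapsto-z$.

\begin{proposition}\label{prop-block}
For $L$ large, there is a block at distance $O(L^{-1/2})$ from the approximate one whose
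levels $P_1,\dots,P_{L-1}$ are balanced. It satisfies $\nabla R_p(p)=0$ on $P_0$ and
$P_L$.
\end{proposition}
Proof: take $\Gamma'=\Gamma^L$. Consider the sum of the energies of the $L$ sheets as a
function of the $x_k^i$, $0<k<L$, on a small ball of fixed radius around the approximate
block. Each sheet consists of four pairs of opposite charges. Up to a constant, its
energy minus $\Re\sum\Phi_{\mathfrak c}$ is a sum of second differences, along two
steps, of a kernel whose derivatives of order $n$ are $O(L^{-n})$. This kernel is
$G-\log|z|$ within a cluster and $G$ between clusters. As $|v_k^i|^2\leq L\cD(v)$, the
first three derivatives of this remainder are $O(L^{-2})$. Summed over the sheets, they
are $O(1/L)$. By \eqref{eq-tail} and \eqref{eq-BL}, the total energy has bounded third
derivative, and its Hessian at the approximate block has bounded inverse.

Its gradient at the approximate block is $O(L^{-1/2})$. Indeed, up to an error of this
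size, we may compute the gradient of each truncated junction at the corresponding
balanced junction. Only the terms of level $L/2$ remain. Up to $O(L^{-2})|v_{L/2}|$, they
are $-2\Re\sum_iv^i_{L/2}/d_i$ for the junction with four chains, and
$2\Re(v^i_{L/2}/d_i)$ for the junction centered at $Ld_i$. These cancel.

The inverse function theorem gives a critical point at distance $O(L^{-1/2})$. It is
balanced because of the symmetry $z\mapsto-z$. The last statement holds because the block
is symmetric about each point of $P_0$ and $P_L$.\cqfd

\subsection{The second variation}\label{sec-second}
Consider a sheet of this block. Choose disks $D_p$ centered at its points, with radius
depending only on $q_p$. We take them so small that the tripled disks are disjoint and
lie in the sets $\{\chi_{\mathfrak c}=1\}$. Let $\Omega$ be the complement of the disks.
Let $\chi_p$ be a cutoff function equal to $1$ on the doubled disk and supported in the
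tripled one. We extend a displacement $v$ to the vector field
$$\tv=\tv^{\,0}+\tv^{\,1},\qquad
\tv^{\,0}=\sum_{\mathfrak c}v_{\mathfrak c}\zeta_{\mathfrak c},\qquad
\tv^{\,1}=\sum_{\mathfrak c}\sum_{p\in\mathfrak c}(v_p-v_{\mathfrak c})\chi_p,$$
where $v_{\mathfrak c}$ is the average of $v$ on $\mathfrak c$. Thus $\tv=v_p$ on the
doubled disk around $p$, and $\nabla\tv$ involves only differences of $v$ at nearby
points.

For $\varphi\in H^1(\C/\Gamma')$, let $u=(U+\varphi)\circ({\rm id}+\tv)^{-1}$ and
$$\cL(\varphi,\tv)=\frac12\int_{({\rm id}+\tv)\Omega}|\nabla u|^2
+\sum_p\left(\frac12\int_{D_p}|\nabla(R_p+\varphi)|^2
+2\pi e_p\langle U+\varphi\rangle_p\right).$$
Here $\langle\cdot\rangle_p$ is the mean value on $\partial D_p$, and sums and integrals
are taken modulo $\Gamma'$. Green's formula gives $\partial_\varphi\cL(0,0)=0$. The
Hessian of $\cL$ at $(0,0)$ is
\begin{equation}\label{eq-hessian}
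\int|\nabla\varphi|^2+2A_1\nabla U\cdot\nabla\varphi+A_2\nabla U\cdot\nabla U,
\end{equation}
where the matrices $A_1$ and $A_2$ are respectively linear and quadratic in $\nabla\tv$.
Let $Q$ be the sum of these Hessians over the sheets of the block, viewed as a real
symmetric bilinear form in $(\varphi,v)$. There is one function $\varphi$ for each sheet.
The next proposition is our non-degeneracy statement.

\begin{proposition}\label{prop-coercive}
For $L$ large, there is a real linear map $v\mapsto\varphi_v$ such that, for all
$\Gamma'$, $v$ and $\psi$,
$$Q\big((\varphi_v+\psi,v),(\varphi_{\overline v}+\psi,\overline v)\big)
\geq c\Big(\cD(v)+\sum_{\rm sheets}\int|\nabla\psi|^2\Big).$$
On each sheet, $\varphi_v$ is smooth, harmonic in the disks $D_p$ and supported in the
sets $O_{\mathfrak c}$. On $O_{\mathfrak c}$ it depends only on the differences of $v$
in $\mathfrak c$.
\end{proposition}
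Proof: fix a sheet. For $\lambda$ real and small, define
$$V_{\mathfrak c}^\lambda=\sum_{p\in\mathfrak c}e_p\log|z-p-\lambda(v_p-v_{\mathfrak c})|,
\qquad
U^\lambda=U+\sum_{\mathfrak c}\chi_{\mathfrak c}(V^\lambda_{\mathfrak c}-V^0_{\mathfrak c}),$$
$$\varphi^\lambda=U^\lambda\circ({\rm id}+\lambda\tv^{\,1})-U,\qquad
\varphi_v=\partial_\lambda\varphi^\lambda|_{\lambda=0},\qquad
Z^\lambda_{\mathfrak c}=(1-\chi_{\mathfrak c})(V^\lambda_{\mathfrak c}-V^0_{\mathfrak c}).$$
The logarithmic singularities cancel in $\varphi^\lambda$, so $\varphi_v$ has the stated
properties.

Let $\cD_{\mathfrak c}$ be the sum of $|v_p-v_{p'}|^2$ over the edges of the block within
distance $CL$ of $\mathfrak c$. Then $\sum_{\mathfrak c}\cD_{\mathfrak c}\leq C\cD(v)$,
and $v$ oscillates by at most $C(L\cD_{\mathfrak c})^{1/2}$ on $\mathfrak c$ and the
neighboring clusters. The charges come in opposite pairs at bounded distance, so Taylor's
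formula gives the following estimates.
\begin{itemize}
\item $|\nabla U|\leq CL^{-2}$ outside the sets $O_{\mathfrak c}$, and
$|\nabla(U-V^0_{\mathfrak c})|\leq CL^{-2}$ in $O_{\mathfrak c}$.
\item For $n,n'\in\{1,2\}$, at $\lambda=0$,
$$|\nabla^{n'}\partial_\lambda^nZ^\lambda_{\mathfrak c}(z)|\leq
C\,\cD_{\mathfrak c}^{n/2}\,(L+{\rm dist}(z,\mathfrak c))^{-1-n'}.$$
\end{itemize}
We evaluate \eqref{eq-hessian} on the sum of $(\varphi_v,\tv^{\,1})$, $(\psi,0)$ and
$(0,\tv^{\,0})$.

{\em The square of $(\varphi_v,\tv^{\,1})$.} Since $\partial_\varphi\cL(0,0)=0$, this is
the second derivative of $\cL(\varphi^\lambda,\lambda\tv^{\,1})$ at $\lambda=0$. The
clusters contribute separately. Choose a function $H$ with compact support in $\C$, equal
to $U-V^0_{\mathfrak c}$ up to a constant near the support of $\chi_{\mathfrak c}$, with
$\|\nabla H\|_{L^2}\leq C/L$. The variation due to $\mathfrak c$ takes place in this
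support. So it is equal to the variation of the same functional, taken on the whole plane
with only the disks of $\mathfrak c$, along
$V^\lambda_{\mathfrak c}+H-Z_{\mathfrak c}^\lambda$. By Green's formula, this planar
functional equals
$$2\pi\Re\Phi_{\mathfrak c}(x+\lambda v)
+\frac12\int_\C|\nabla(H-Z^\lambda_{\mathfrak c})|^2+\mbox{constant}.$$
Its second derivative is
$2\pi\Re\Phi''_{\mathfrak c}(v,v)+O(L^{-2}\cD_{\mathfrak c})$.

{\em The product of $(\varphi_v,\tv^{\,1})$ and $(\psi,0)$.} Away from its poles, the
Laplacian of $U^\lambda$ is $-\sum\Delta Z_{\mathfrak c}^\lambda$, which is supported
where $\tv^{\,1}=0$. By Green's formula, the product is
$\sum_{\mathfrak c}\int\psi\,\Delta\partial_\lambda Z^\lambda_{\mathfrak c}$. Each
function $\Delta\partial_\lambda Z_{\mathfrak c}^\lambda$ is supported in
$O_{\mathfrak c}$ and has integral zero. By the Poincar\'e inequality, its contribution
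is $O(L^{-1}\cD_{\mathfrak c}^{1/2}\|\nabla\psi\|_{L^2(O_{\mathfrak c})})$.

{\em The terms containing $\tv^{\,0}$.} The gradient of $\tv^{\,0}$ vanishes in the sets
$O_{\mathfrak c}$, so the product with $(\varphi_v,\tv^{\,1})$ is zero. On the support of
$\zeta_{\mathfrak c}$, this gradient is $O(L^{-1/2}\cD_{\mathfrak c}^{1/2})$. By the
estimate of $\nabla U$, the remaining terms are
$O(L^{-3}\cD(v)+L^{-3/2}\cD(v)^{1/2}\|\nabla\psi\|_{L^2})$.

Summing over the $L$ sheets, the quadratic form of $Q$ at $(\varphi_v+\psi,v)$ is
$$\sum\int|\nabla\psi|^2+2\pi\Re B_L(v,v)
+O(L^{-1/2})\Big(\cD(v)+\sum\int|\nabla\psi|^2\Big).$$
We conclude by polarization and \eqref{eq-BL}.\cqfd

\medskip

A block may also be traversed backward, from $P_L$ to $P_0$. This changes the signs of
$U$ and $\varphi_v$, and propositions \ref{prop-block} and \ref{prop-coercive} remain
true.

\section{Proof of Theorem \ref{th3}}\label{sec-construction}
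\subsection{The configuration}
After a rotation, $\Gamma$ has a basis $\omega_1,\omega_2$ with
$|\arg\omega_i|\leq\pi/6$: take $\omega_1>0$ and add a large multiple of it to
$\omega_2$. Define
$$\Gamma_{2i}=2^{-i}\Gamma,\qquad\Gamma_{2i+1}=2^{-i}(\Z\omega_1+\Z\omega_2/2).$$
Let $(\omega,\omega')$ be $(\omega_1,\omega_2)$ for $j=0$ and $(\omega_2/2,\omega_1)$ for
$j=1$. Then $\Gamma_j=\Z\omega+\Z\omega'$ and $\Gamma_{j+1}=\Z\omega+\Z\omega'/2$. For
$N$ odd and large, $d_1=\omega$ and $d_2=N\omega+\omega'$ form a basis of $\Gamma_j$
which satisfies \eqref{eq-sector}, and
$$\{d_1/2,d_2/2\}+\Gamma_j=d_1/2+\Gamma_{j+1}.$$
Fix $L$ such that propositions \ref{prop-block} and \ref{prop-coercive} hold for these
two bases. We rescale the two blocks, and multiply the weights by $2^{-j}$. This gives,
for every $j\geq0$, a $\Gamma_j$-periodic block which goes from a translate of $\Gamma_j$
with weight $4\cdot2^{-j}$ to a translate of $\Gamma_{j+1}$ with weight $4\cdot2^{-j-1}$.

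Start from $P_0=\Gamma$. In stage $j$, traverse the $j$-th block $n_j$ times, alternately
forward and backward. As $n_j$ is odd, stage $j+1$ can start where stage $j$ ends. This
defines the levels $P_k$ for $k\geq0$, and we let $P_{-k}=P_k$. All levels are balanced
by proposition \ref{prop-block}. By induction, stage $j$ starts from $b_j+\Gamma_j$ with
$2b_j\in\Gamma_j$, so the configuration is invariant under $z\mapsto-z$.

We give $D_p$ the radius $r_p=r\sqrt{q_p}$, with $r$ small and fixed. For the sheet $h$ we
write $U_h$, $\Omega_h$, $\tv_h$ for the objects of section \ref{sec-blocks}. If it belongs
to stage $i$, we write $a(h)=a_i$ and $\Gamma(h)=\Gamma_i$. After dividing lengths by $a(h)$
and weights by $a(h)^2$, there are only finitely many different sheets up to translation.
From now on, constants may depend on these sheets, hence on $L$ and $r$, but not on $t$,
on the stage, or on the sequence $(n_j)$. We write $\mu=|\log t|$.

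\subsection{The necks}
Fix $\alpha\in(0,1)$. Let $\Lambda$ be the Dirichlet to Neumann map of the unit disk,
$\Lambda e^{in\theta}=|n|e^{in\theta}$. The following lemma is proved in appendix
\ref{appB}.

\begin{lemma}\label{lem-neck}
Let $f=(f^+,f^-)$ range over a bounded set of pairs of $C^{2,\alpha}$ functions with mean
zero on the unit circle. For $\tau>0$ small there is a compact embedded minimal annulus
$N(\tau,f)$, with interior in the cylinder $|z|<1$, which has the following properties.
\begin{enumerate}
\item Near its boundary, it consists of the graphs of two functions $\tau g^\pm$. On the
circle $|z|=1$ we have $g^\pm=f^\pm\pm\ell\pm J/2$, where $J\in\R$ and $\ell$ is a real
linear function of $z$.
\item The function $\nu^\pm=\partial_{|z|}g^\pm/\sqrt{1+\tau^2|\nabla g^\pm|^2}$ has mean
value $\pm1$ on this circle.
\item We have $J=2\log(2/\tau)+O(\tau)$ and, in $C^{1,\alpha}$,
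$$n^\pm:=\nu^\pm\mp\ell=\pm1+\Lambda f^\pm+O(\tau).$$
The first derivatives of these remainders with respect to $f$ and $\log\tau$ are also
$O(\tau)$.
\item It contains a point where $|K|\geq\tau^{-2}/2$.
\end{enumerate}
The construction commutes with $z\mapsto-z$.
\end{lemma}

\subsection{The equations}
Fix a large integer $j_*$. No constant will depend on it. For $0\leq j<j_*$, we set up a
problem involving the sheets of stages $j,\dots,j_*-1$. A level is {\em free} if both
adjacent sheets are among these. Let $\cX_j$ be the space of $\Gamma_j$-periodic triples
$X=(v,s,\varphi)$ such that:
\begin{itemize}
\item $v_p\in\C$ and $s_p\in\R$ vanish outside the free levels, and $s$ has mean zero on
each level;
\item for each sheet, $\varphi_h$ is a continuous function modulo constants, of class
$C^{2,\alpha}$ on $\overline\Omega_h$ and harmonic in the disks;
\item $v$ is odd, and $s$ and $\varphi$ are even, under $z\mapsto-z$.
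\end{itemize}
Sums and integrals are now taken modulo $\Gamma_j$.

Our candidate for the sheet $S_h$ is the graph of $tu_h$ over
$({\rm id}+\tv_h)\Omega_h$, where
$$u_h=(U_h+\varphi_h)\circ({\rm id}+\tv_h)^{-1}.$$
For $p\in P_k$, let $\sigma_p=q_p+s_p$ and $\tau_p=t\sigma_p/r_p$. Identify
$\partial D_p+v_p$ with the unit circle, and let $f_p^\pm$ be the restriction of
$u_{k\pm1/2}/\sigma_p$ to this circle, minus its mean value. Our candidate for the neck is
$N(\tau_p,f_p)$, scaled by $r_p$ and placed over $D_p+v_p$. On the free levels, lemma
\ref{lem-neck} gives $\ell_p$, $J_p$ and $n_p^\pm$. On the other levels there is no neck,
and we set $n_p^\pm=\pm1+\Lambda f_p^\pm$ on the side where there is a sheet. Write
$$[\varphi]_p=\langle\varphi_{k+1/2}\rangle_p-\langle\varphi_{k-1/2}\rangle_p,$$
$$W=\sqrt{1+t^2|\nabla u|^2},\qquad
T_t(u)=\frac{W-1}{t^2}\,{\rm Id}-\frac{\nabla u\otimes\nabla u}W .$$
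We define a linear form $\cF_j(X)$ on $\cX_j$ by
\begin{align*}
\cF_j(X)(X')={}&\sum_h\int_{({\rm id}+\tv_h)\Omega_h}
\Big(\frac{\nabla u_h\cdot\nabla\varphi_h'}W+T_t(u_h):\nabla\tv_h'\Big)\\
&+\sum_{p,\pm}\sigma_p\int_0^{2\pi}n_p^\pm\,\varphi'_{k\pm1/2}\,d\theta
+2\pi\sum_ps'_p\big([U+\varphi]_p-\sigma_pJ_p\big).
\end{align*}
In the first line, $\varphi'_h$ and $\tv'_h$ are transported by ${\rm id}+\tv_h$. This line
is the first variation of $t^{-2}\sum\int(W-1)$. The additive constants in $\varphi$ and
$\varphi'$ play no role, because $s$ and $s'$ have mean zero. We will solve $\cF_j(X)=0$,
and check in section \ref{sec-surface} that the sheets and necks then fit together.

\medskip

We need some norms. For $\gamma\in\Gamma(h)$, consider the disk of center $\gamma$ and
radius $Ra$, where $a=a(h)$ and $R$ is a large constant. The {\em local size} of $X$ is
$$|X|_{h,\gamma}=\|\nabla\tv_h\|_{C^{1,\alpha}}+a^{-1}\|\nabla\varphi_h\|_{C^{1,\alpha}}
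+a^{-2}\mu^{1/2}\max|s_p|.$$
The norms are taken on the part of $\Omega_h$ in this disk, with the variable $z$ rescaled
by $1/a$. The maximum is over the points of the two adjacent levels in the disk.

A {\em source} is a linear form presented as
$$\cE(X')=\sum_h\int_{\Omega_h}(\xi_h\cdot\nabla\varphi'_h+\Xi_h:\nabla\tv'_h)
+\sum_{p,\pm}\int_0^{2\pi}b_p^\pm\varphi'_{k\pm1/2}\,d\theta+\sum_pc_ps'_p,$$
where each $b_p^\pm$ has mean zero and the data have the symmetries of the problem. Its
local size is, with the same conventions,
$$|\cE|_{h,\gamma}=a^{-1}\|\xi_h\|_{C^{1,\alpha}}+a^{-2}\big(\|\Xi_h\|_{L^2}
+\max\|b^\pm_p\|_{C^{1,\alpha}}+\mu^{-1/2}\max|c_p|\big).$$
Given positive numbers $w_h$, let
$$\|X\|_w^2=\sum_hw_h^2\Big(\frac{a(h)}{a_j}\Big)^4
\sum_{\gamma\in\Gamma(h)/\Gamma_j}|X|^2_{h,\gamma},$$
and define $\|\cE\|_w$ in the same way. We call $w$ {\em admissible} if, for adjacent
sheets $h$ and $h'$,
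$$|\log w_h-\log w_{h'}|\leq\varepsilon\min(a(h),a(h'))/a_j .$$
The constant $\varepsilon\in(0,1)$ is chosen in lemma \ref{lem-linear}.

Let $Q$ now denote the sum over all blocks of the forms of section \ref{sec-second}. Define
$$\bL X(X')=Q((\varphi,v),(\varphi',v'))
+2\pi\sum_p\big(s_p[\varphi']_p+s'_p[\varphi]_p-\mu_ps_ps'_p\big),$$
where $\mu_p=2\log\frac{2r_p}{tq_p}-2$. For $t$ small we have $\mu_p\geq\mu$.

\begin{lemma}\label{lem-nonlinear}
We have $\cF_j(X)=\cF_j(0)+\bL X+\cN(X)$, where $\cF_j(0)$ is a source of local size at
most $C\mu^{-1/2}$ and $\cN(X)$ is a source. If $X$ and $Y$ have local size at most
$\eta_0$ everywhere, with $\eta_0$ small, then for all admissible $w$,
$$\|\cN(X)-\cN(Y)\|_w\leq C(\eta_0+t)\|X-Y\|_w .$$
\end{lemma}
Proof: let $\cF^0$ be obtained from $\cF_j$ by setting $t=0$ in the first line and dropping
the remainders of lemma \ref{lem-neck}. Pulled back to $\Omega_h$ and rescaled, the
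coefficients in the first line are smooth functions of $\nabla\tv_h$, of
$a^{-1}\nabla(U_h+\varphi_h)$ and of $t^2a^2$. The functions $f_p^\pm$ are uniformly bounded,
$\tau_p\leq Ct$, and the remainder in $n_p^\pm$ has mean zero. So $\cF_j-\cF^0$ is a source
whose local size and local Lipschitz constant are $O(t)$.

The form $\cF^0$ is the differential of
$$\sum_h\cL(\varphi_h,\tv_h)+2\pi\sum_p\Big(s_p[U+\varphi]_p
-\int_{q_p}^{\sigma_p}2\sigma\log\frac{2r_p}{t\sigma}\,d\sigma\Big),$$
whose Hessian at $0$ is $\bL$. The only nonlinear terms in $\cF^0$ are its first line and
$\sigma_p\log\sigma_p$. They are local, with bounded second derivatives after rescaling. As
$w_h$ and $a(h)$ are comparable on adjacent sheets, the estimate for $\cN$ follows.

It remains to compute $\cF^0(0)$. Its $\varphi'$ component is
$\partial_\varphi\cL(0,0)=0$. The tensor $T_0(U_h)$ is divergence free, so its $v'$
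component is
$$2\pi\sum_pq_p\big(\nabla R_p^+(p)-\nabla R_p^-(p)\big)\cdot v'_p,$$
which vanishes by \eqref{eq-balance}. In its $s'$ component we may subtract a constant on
each level. By periodicity, $[U]_p$ oscillates by at most $Ca^2$ on a level. This gives the
local size $C\mu^{-1/2}$.\cqfd

\subsection{The linearized equations}
\begin{lemma}\label{lem-linear}
There exist $\varepsilon$ and $C$ such that the following holds for $t$ small. For every
source $\cE$ there is a unique $X\in\cX_j$ with $\bL X=\cE$, and $\|X\|_w\leq C\|\cE\|_w$
for all admissible $w$.
\end{lemma}
Proof: we use a weighted energy estimate of Agmon type. Let
$$E_w(X)^2=\sum_hw_h^2\Big(a(h)^2\int|\nabla\tv_h|^2+\int|\nabla\varphi_h|^2
+\mu\sum_ps_p^2\Big),$$
the last sum being over the two levels adjacent to $h$. Write $\varphi=\varphi_v+\psi$, and
choose the additive constants so that each $\psi_h$ has mean zero. On a block with $a(h)=a$,
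the quantity $\sum_h(a^2\int|\nabla\tv_h|^2+\int|\nabla\varphi_h|^2)$ is comparable to
$$e=a^2\cD(v)+\sum_h\int|\nabla\psi_h|^2 .$$
The form $Q$ of the block is bounded for this norm. After rescaling, the lower bound in
proposition \ref{prop-coercive} is $c\,e$.

Modulo $\Gamma_j$, the graph of the block is a periodic grid whose sides have a number of
edges comparable to $a_j/a$. The mean of $v$ is zero, because $v$ is odd. So the Poincar\'e
inequalities on this grid and on $\C/\Gamma_j$, and the trace inequality, give
\begin{equation}\label{eq-poincare}
\sum_p|v_p|^2\leq C\frac{a_j^2}{a^2}\cD(v),\qquad
\sum_p\langle\psi_h\rangle_p^2\leq C\frac{a_j^2}{a^2}\int|\nabla\psi_h|^2 .
\end{equation}
Define $X^*\in\cX_j$ as follows, for $p$ in a free level $P_k$:
$$v_p^*=w_{k+1/2}^2\overline{v_p},\qquad s_p^*=-w_{k+1/2}^2s_p,\qquad
\psi^*_h=w_h^2\psi_h,\qquad\varphi^*=\varphi_{v^*}+\psi^* .$$
On a block we have $w_h^2=\widehat w^2(1+O(\varepsilon a/a_j))$ for some constant
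$\widehat w$. By \eqref{eq-poincare}, the difference
$(v^*,\psi^*)-\widehat w^2(\overline v,\psi)$ has norm at most
$C\varepsilon\widehat w^2e^{1/2}$. Hence $E_{1/w}(X^*)\leq CE_w(X)$, and the block
contributes at least $(c-C\varepsilon)\widehat w^2e$ to $Q((\varphi,v),(\varphi^*,v^*))$.
We fix $\varepsilon$ so that $C\varepsilon\leq c/2$.

The other terms of $\bL X(X^*)$ are $2\pi$ times the sum over $p$ of
$$w_{k+1/2}^2\mu_ps_p^2+s_p[\varphi_{v^*}]_p+s^*_p[\varphi_v]_p
+(w^2_{k+1/2}-w^2_{k-1/2})\,s_p\langle\psi_{k-1/2}\rangle_p .$$
The function $\varphi_v$ is bounded by $Ca$ times the differences of $v$ in the cluster.
Together with \eqref{eq-poincare}, this shows that the last three terms add up to
$O(\mu^{-1/2})E_w(X)^2$. So if $t$ is small and $\bL X=\cE$,
$$c\,E_w(X)^2\leq\bL X(X^*)=\cE(X^*)\leq Ca_j^2\|\cE\|_wE_w(X).$$
This is the desired estimate, with $L^2$ norms in place of the H\"older norms of $X$.

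Locally $\nabla\tv_h$ lies in a fixed finite dimensional space, where all norms are
equivalent. By \eqref{eq-hessian}, the Laplacian of $\varphi_h$ is the divergence of
$(\xi_h-A_1\nabla U_h)1_{\Omega_h}$, plus the measures $(\pm s_p-b_p^\pm)d\theta$ on the
circles. The Schauder estimates for Newtonian and single layer potentials bound the local
$C^{1,\alpha}$ norm of $\nabla\varphi_h$ on $\overline\Omega_h$ by the norms of these data and
the $L^2$ norm of $\nabla\varphi_h$ on a larger disk. Summing the squares gives
$\|X\|_w\leq C\|\cE\|_w$.

Finally, given $(v,s)$, the equation for each $\varphi_h$ has a unique solution modulo
constants, since its right-hand side has integral zero. What remains is a finite square
linear system for $(v,s)$. It is injective by the estimate, hence invertible.\cqfd

\subsection{Solving the equations}
The source $\cF_0(0)$ is small at each neck, but the number of necks per period of $\Gamma_0$
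is not bounded. We therefore add the stages one at a time, starting with the finest. At each
step the new error involves a bounded number of necks per level and per period.

\begin{proposition}\label{prop-solve}
If $A$ is large and $t$ is small, then for each $j<j_*$ the equation $\cF_j(X)=0$ has a
solution $X^j\in\cX_j$ whose local size is at most $C\mu^{-1/2}$ everywhere.
\end{proposition}
Proof: let $\eta=\mu^{-1/2}$. We argue by descending induction, starting from $X^{j_*}=0$.
Let $\beta_j$ be the largest local size of $X^j$ on the sheets $\pm(k_j+\frac12)$, with
$\beta_{j_*}=0$. Extend $X^{j+1}$ by zero to an element of $\cX_j$, and let
$\cE=\cF_j(X^{j+1})$.

We claim that $\cE$ is a source supported on stage $j$ and the sheets
$\pm(k_{j+1}+\frac12)$. Its local size is at most $C(\eta+\beta_{j+1})$ on the sheets adjacent
to the levels $\pm k_{j+1}$, and at most $C\eta$ elsewhere. To see this, split a test vector
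as $X'=X'_{\rm old}+X'_{\rm new}$, where $X'_{\rm old}$ consists of the components already
present in the problem of index $j+1$.
\begin{itemize}
\item Averaging $X'_{\rm old}$ over $\Gamma_{j+1}/\Gamma_j$ shows that
$\cF_{j+1}(X^{j+1})$ vanishes on it. So $\cE(X'_{\rm old})$ reduces to the remainders in
$n_p^\pm$ on the levels $\pm k_{j+1}$, which have size $O(t)$.
\item $\cE(X'_{\rm new})$ differs from $\cF_j(0)(X'_{\rm new})$ only on the levels
$\pm k_{j+1}$ and the adjacent sheets, by terms of size $O(\beta_{j+1})$. These sheets have a
bounded number of disks modulo $\Gamma_j$. So on them, $\nabla\varphi_h$ controls $\varphi_h$
modulo constants, and $\nabla\tv'_h$ controls the odd displacement $v'$, hence also
$v'_{\rm new}$. This lets us write all terms as sources in $X'$, with the stated bounds.
\end{itemize}

For each sheet $m>0$ of stage $j$, define an admissible weight $w^m$, even in $h$, by
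$$w^m_h=e^{-\varepsilon|h-m|}\quad(k_j<h<k_{j+1}),\qquad
w^m_h=w^m_{h-1}e^{\varepsilon a(h)/a_j}\quad(h>k_{j+1}).$$
Let $\|\cdot\|=\max_m\|\cdot\|_{w^m}$. Assume that $e^{\varepsilon A}\geq4$. Since
$n_ia_i\geq A$, each weight is multiplied by at least $4$ across each stage $i>j$, while
$(a_i/a_j)^2=2^{j-i}$. Take $m=|h|$ if $h$ is in stage $j$, and $m=k_{j+1}-\frac12$ otherwise.
We obtain, for all $Y\in\cX_j$,
\begin{equation}\label{eq-decay}
|Y|_{h,\gamma}\leq4\cdot2^{j-i}\|Y\|\qquad\mbox{on stage }i\geq j.
\end{equation}
By the claim, $\|\cE\|\leq C(\eta+\beta_{j+1})$, and
$\|\cE\|_{w^m}\leq C(\eta+e^{-\varepsilon A}\beta_{j+1})$ for $m=k_j+\frac12$.

We look for $X^j=X^{j+1}+Y^j$, where $Y^j$ is a fixed point of
$$Y\mapsto-\bL^{-1}\big(\cE+\cN(X^{j+1}+Y)-\cN(X^{j+1})\big).$$
By lemmas \ref{lem-nonlinear} and \ref{lem-linear}, this map is $\frac12$-Lipschitz for each
norm $\|\cdot\|_{w^m}$, as long as the local sizes stay below a fixed $\eta_0$. Suppose that
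this is so on the ball $\|Y\|\leq2\|\bL^{-1}\cE\|$. Then there is a fixed point in this ball,
and $\|Y^j\|_{w^m}\leq2\|\bL^{-1}\cE\|_{w^m}$ for each $m$. Hence
$$\|Y^j\|\leq C_0(\eta+\beta_{j+1}),\qquad
\beta_j\leq C_0(\eta+e^{-\varepsilon A}\beta_{j+1}),$$
with $C_0$ independent of $A$. Fix $A$ so that also $C_0e^{-\varepsilon A}\leq\frac12$. By
induction $\beta_j\leq2C_0\eta$, and all the balls have radius at most $C_0(1+2C_0)\eta$.
Summing \eqref{eq-decay} over the steps, all the local sizes which occur are at most
$8C_0(1+2C_0)\eta$. This is less than $\eta_0$ for $t$ small, which closes the
induction.\cqfd

\subsection{The surface}\label{sec-surface}
Consider the solution $X^0$. By symmetry, $\cF_0(X^0)$ also vanishes on test vectors which
are not symmetric under $z\mapsto-z$. The maps ${\rm id}+\tv_h$ are diffeomorphisms because
$\nabla\tv_h$ is small. We finish the proof in the following points.

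\begin{itemize}
\item {\em The sheets and the necks fit together.}

Testing with $\varphi'$ shows that each sheet is minimal, and gives its conormal derivative on
the circles. Testing with $s'$ shows that $[U+\varphi]_p-\sigma_pJ_p$ is constant on each free
level. We make it zero by choosing the additive constants of the $u_h$ one after the other.

Fix $p$ in a free level $P_k$, rescale its disk to the unit disk, and let
$\widehat g^\pm=u_{k\pm1/2}/\sigma_p$. After a vertical translation, we have
$\widehat g^\pm=g^\pm\mp\ell$ on the unit circle, and the conormal derivative of
$\widehat g^\pm$ is $\nu^\pm\mp\ell$. Since $\partial_{|z|}\ell=\ell$ there, it follows that
$$\nabla\widehat g^\pm=\nabla g^\pm\mp\nabla\ell+O(\tau^2|\nabla\ell|)$$
on the circle. We must show that $\ell=0$. Let $\mathbf n=e^{i\theta}$. The tensor $T_t(u_h)$
is divergence free on a minimal graph, so testing with $v'$ gives
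$\sum_\pm\int T_\tau(\widehat g^\pm)\mathbf n\,d\theta=0$. Conservation of the horizontal flux
in the neck gives $\sum_\pm\int T_\tau(g^\pm)\mathbf n\,d\theta=0$. Now
$T_0(g)=\frac12|\nabla g|^2{\rm Id}-\nabla g\otimes\nabla g$. Using
$\int\partial_\theta g\,d\theta=0$, one finds for any $g$
$$\int_0^{2\pi}\big(T_0(g\mp\ell)-T_0(g)\big)\mathbf n\,d\theta
=\pm\nabla\ell\int_0^{2\pi}\partial_{|z|}g\,d\theta .$$
Subtracting the two flux identities therefore gives $4\pi\nabla\ell=O(\tau^2|\nabla\ell|)$.
So $\ell=0$ and the Cauchy data agree. By elliptic regularity, the union of the sheets and
necks is a smooth minimal surface.

\item {\em The limit $j_*\to\infty$.}

Translate vertically so that $u_{1/2}$ has mean zero. Since $\tv_h(0)=0$, the displacements
are bounded. Each sheet and each neck is then bounded in $C^{2,\alpha}$ independently of $j_*$.
By a diagonal argument, they all converge in $C^2$ along a subsequence. The limit is a
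connected $\Gamma$-periodic minimal surface $M$ without boundary. Its pieces satisfy the same
estimates, including the estimate of appendix \ref{appB} from which the embeddedness and the
curvature of the necks are deduced. As $r_p\tau_p=t\sigma_p$ is comparable to $t2^{-j}$ in
stage $j$, point 4 of Theorem \ref{th3} follows.

\item {\em $M$ is embedded, and points 1 to 3 hold.}

Extend each $u_h$ periodically across the disks, keeping the bound $|\nabla u_h|\leq Ca(h)$.
Let $h$ be in stage $j$. At a neck between the sheets $h$ and $h+1$, the mean value of
$u_{h+1}-u_h$ is $\sigma_pJ_p$, which is comparable to $2^{-j}(j+\mu)$. Every point of $\C$ is
within distance $Ca_j$ of such a neck, and over this distance $u_{h+1}-u_h$ varies by at most
$C2^{-j}$. So for $t$ small,
\begin{equation}\label{eq-gap}
c\,g_j\leq t(u_{h+1}-u_h)\leq Cg_j\qquad\mbox{on }\C.
\end{equation}
In particular the sheets are disjoint.

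The interior of a neck of level $k$ lies over a disk which is removed from the sheets
$k\pm\frac12$. This disk is disjoint from the other disks of the levels $k-1$, $k$ and $k+1$. By
the maximum principle, the neck lies between the graphs of $tu_{k-1/2}-Ct2^{-j}$ and
$tu_{k+1/2}+Ct2^{-j}$. Since $\mu$ is large, \eqref{eq-gap} shows that it meets no other sheet
and no other neck. So $M$ is embedded.

Let $z_h$ be the mean value of $tu_h$, and translate so that $z_{1/2}=0$. Point 1 follows from
\eqref{eq-gap}. Point 3 follows from the gradient bound, periodicity, and the choice of $r$. As
$h\to\pm\infty$, the functions $tu_h$ tend strictly monotonically and uniformly to $\sup z_h$
and $\inf z_h$. The necks of level $k$ lie between the graphs of $tu_{k\pm3/2}$. This gives
point 2.

\item {\em $M$ is complete.}

A path which crosses the sheet $h$, from a neck of one adjacent level to a neck of the other,
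has length at least $c\,a(h)$, because the doubled disks are disjoint. Crossing stage $j$
therefore takes a length at least $cLn_ja_j\geq cLA$. So a path of finite length stays in
finitely many sheets and levels. Their union is compact modulo $\Gamma$, so the path converges
in $M$.

\item {\em $M$ has infinite genus and one end.}

Two consecutive sheets are joined by infinitely many necks, so the genus is infinite. Remove
from $M$ the parts of finitely many sheets lying over large topological disks, together with
the necks attached to these parts. What remains of each sheet is connected, and is still joined
to the next sheet by necks. Such compact sets exhaust $M$, so $M$ has one end.\cqfd
\end{itemize}

\appendix
\section{A computation for the junctions}\label{appA}
We prove proposition \ref{prop-junction}.

\medskip

{\em Balancing.} Let $\sum c_nz^{m-n}$ be either $z^2-d_i^2$ or $(z^2-d_1^2)(z^2-d_2^2)$.
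Define
$$y_k(z)=\sum_{n=0}^mc_n\,k(k+1)\cdots(k+n-1)\,z^{m-n}.$$
Then $y_0=z^m$, and comparing coefficients gives
\begin{equation}\label{eq-rec}
k\,y_{k+1}=(m+k)y_k-zy_k'.
\end{equation}
For $m=2$, the roots of $y_k$ are $\pm d_i\sqrt{k(k+1)}$. For $m=4$ and $k\geq1$, they are
$\pm x_k^1$ and $\pm x_k^2$, with
$$x^1_k=d_1\sqrt{(k+2)(k+3)}\,/\,\vartheta_k,\qquad x_k^2=d_2\sqrt{k(k+1)}\;\vartheta_k.$$
Here $\kappa=d_1/d_2$, and $\vartheta_k$ is the root close to $1$ of
$$\vartheta^4-(1+\kappa^2)\vartheta^2+\kappa^2\frac{(k+2)(k+3)}{k(k+1)}=0.$$
For $\kappa$ small, this root is an analytic function of $\kappa$ and $1/k\in[0,1]$. It equals
$1$ when either variable is zero. So the roots form a junction with the stated asymptotics, and
the steps of $x^i/d_i$ converge uniformly in $k$ as $\kappa\to0$.

Let $p$ be a root of $y_k$, $k\geq1$. Evaluating \eqref{eq-rec} and its derivative at $p$ gives
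$$\frac{y'_{k+1}(p)}{y_{k+1}(p)}=\frac{y_k''(p)}{y_k'(p)}-\frac{m+k-1}p .$$
We also have $y'_{k-1}(p)/y_{k-1}(p)=(m+k-1)/p$. This follows from \eqref{eq-rec} if $k\geq2$,
and from $y_0=z^m$ if $k=1$. Therefore
$$\frac{\partial(\Phi_{k-1}+\Phi_k)}{\partial p}
=\frac{y_k''(p)}{y_k'(p)}-\frac{y'_{k-1}(p)}{y_{k-1}(p)}-\frac{y'_{k+1}(p)}{y_{k+1}(p)}=0.$$

{\em Two real chains.} Consider the chains $\pm\rho_k$, $k\geq1$, with center $0$, in the
following two cases:
\begin{itemize}
\item[(a)] $\rho_k=\sqrt{k(k+1)}$, and the center has charge $2$;
\item[(b)] $\rho_k=\sqrt{(k+2)(k+3)}$, and the center has charge $4$.
\end{itemize}
Both are balanced. For (b), multiply the balancing equation at $x^1_k$ by $d_1$ and let
$\kappa\to0$. We claim that their Hessians, which are real, satisfy $B(v,v)\geq c\,\cD(v)$ for
real $v$. By \eqref{eq-tail}, $B$ is the sum of a coercive form and a compact one. So it suffices
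to prove that $B(v,v)>0$ when $0<\cD(v)<\infty$.

Split $v$ into a part which takes equal values on the two chains and a part which takes opposite
values $\pm o_k$, with $o_0=0$. These parts are orthogonal for $B$, by symmetry. A pair of points
contributes $-e_pe_{p'}(v_p-v_{p'})^2/(p-p')^2$ to $\Phi_k''(v,v)$. For the first part, only pairs
of opposite charges contribute, so $B$ is positive.

For the second part, $B$ is given by a symmetric tridiagonal matrix acting on $(o_k)_{k\geq1}$.
Its off-diagonal entries are $-\gamma_k$, where
$$\gamma_k=\frac2{(\rho_{k+1}-\rho_k)^2}-\frac2{(\rho_{k+1}+\rho_k)^2}>0.$$
Dilations preserve the balancing equations, so this matrix annihilates the sequence $(\rho_k)$.
Hence, if $o$ has finite support,
$$B(o,o)=\sum_{k\geq1}\gamma_k\rho_k\rho_{k+1}
\Big(\frac{o_{k+1}}{\rho_{k+1}}-\frac{o_k}{\rho_k}\Big)^2 .$$
Such sequences are dense for the norm $\cD^{1/2}$. By Fatou's lemma, $B(o,o)$ is at least the
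right-hand side whenever $\cD(o)<\infty$. The right-hand side vanishes only on multiples of
$\rho$, and $\cD(\rho)=\infty$. This proves the claim.

By \eqref{eq-sector} we have $\Re d_i^{-2}\geq\frac12|d_i|^{-2}$. So case (a) proves the
proposition for the junctions with two chains.

\medskip

{\em Four chains.} Write $B=d_1^{-2}B^1_\kappa+d_2^{-2}B^2_\kappa$. Here $B^1_\kappa$ is the
Hessian of the terms which involve only the center and the chains $\pm x^1$, computed at $x/d_1$,
and $B^2_\kappa$ is the Hessian of all other terms, computed at $x/d_2$. For each of these two
groups of terms, \eqref{eq-tail} holds uniformly in $\kappa$. So both forms converge in norm as
$\kappa\to0$. The limit $B^1_0$ is the form of case (b).

Normalize $v_0=0$ and write $v=v^1+v^2$, where $v^i$ is supported on the chains $\pm x^i$. Then
$B_0^2(v^2,v^2)$ is the form of case (a). Indeed, in the limit the chains $\pm x^1/d_2$ sit at the
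origin. For $k\geq1$, their steps are zero, so by \eqref{eq-I} they do not interact with the other
chains. For $k=0$, they reduce the charge of the center from $4$ to $2$. Consequently, for $\kappa$
small and with constants independent of $\kappa$,
$$\Re B(v,\overline v)\geq\frac c{|d_1|^2}\cD(v^1)
+\frac1{|d_2|^2}\Big(c\,\cD(v^2)-C\sqrt{\cD(v^1)\cD(v^2)}-C\,\cD(v^1)\Big).$$
This is at least a positive multiple of $\cD(v)$ if $\kappa_0$ is small.\cqfd

\section{Deformations of a catenoidal neck}\label{appB}
We prove lemma \ref{lem-neck}. Define $S$ by $\tau\cosh S=1$. Consider the catenoid
$(\cosh y\,e^{i\theta},y)$, $|y|\leq S$, with unit normal $(-e^{i\theta}/\cosh y,\tanh y)$. Fix a
smooth, rotationally invariant vector field along the catenoid whose normal component is $1$. We
take it equal to the normal near $y=0$, and to the vertical vector $(0,1/\tanh y)$ for $|y|\geq1$.
We move the catenoid by $\phi(y,\theta)$ times this field, and scale the result by $\tau$. For
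$\pm y\geq1$ we obtain the graph of $\tau g^\pm$, where
\begin{equation}\label{eq-g}
g^\pm(\tau\cosh y\,e^{i\theta})=y+\phi(y,\theta)/\tanh y.
\end{equation}
Let $\|\phi\|_*$ be the $C^{2,\alpha}$ norm of $\phi/\cosh y$. The surface is minimal if and only
if
$$\mathcal J\phi:=\phi_{yy}+\phi_{\theta\theta}+\frac{2\phi}{\cosh^2y}=\mathcal Q(\phi),$$
where $\mathcal Q$ is at least quadratic. For $|y|\geq1$, this is the minimal graph equation
multiplied by $\cosh^2y$. The nonlinear part of the graph equation is cubic, and the slope of the
catenoid is $O(1/\cosh y)$. Hence
$$\|\mathcal Q(\phi)\|_{C^{0,\alpha}}\leq C(\|\phi\|_*^2+\cosh S\,\|\phi\|_*^3),$$
with the corresponding bound for the differential. On a ball $\|\phi\|_*\leq C\tau$, the map
$\mathcal Q$ is thus $O(\tau^2)$ and its differential is $O(\tau)$.

We impose the following conditions on the Fourier modes $e^{in\theta}$.
\begin{itemize}
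\item For $|n|\geq2$: $g^\pm=f^\pm$ on the unit circle.
\item For $|n|=1$: $g^++g^-=f^++f^-$ on the unit circle, and $\phi=0$ at $y=0$.
\item For $n=0$: $\phi_y=0$ at $y=0$, and the vertical flux across the curve $y=0$ is $2\pi$ before
scaling.
\end{itemize}
This flux is $2\pi-\int\phi(0,\theta)\,d\theta+O(\|\phi\|^2_*)$. So the last condition prescribes
the mean value $\phi_{\rm av}$ of $\phi(0,\cdot)$ as a quadratic remainder.

The linear problem $\mathcal J\phi=F$, with these conditions and with $\phi_{\rm av}$ given, has a
unique solution, and
\begin{equation}\label{eq-neck-linear}
\|\phi\|_*\leq C(\|F\|_{C^{0,\alpha}}+|\phi_{\rm av}|+\tau\|f\|_{C^{2,\alpha}}).
\end{equation}
For $|n|\leq1$, this follows by variation of constants from $y=0$. The homogeneous solutions are
$\tanh y$ and $y\tanh y-1$ for $n=0$, and $1/\cosh y$ and $\sinh y+y/\cosh y$ for $|n|=1$. On the
modes $|n|\geq2$, the operator $-\mathcal J$ is coercive. The $L^2(d\theta)$ norm $m(y)$ of this
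part of $\phi$ satisfies $m''\geq2m-C\|F\|_\infty$ weakly. By the maximum principle,
$$m(y)\leq C\|F\|_\infty+C\|f\|_\infty\frac{\cosh(\sqrt2y)}{\cosh(\sqrt2S)}.$$
Schauder estimates then give \eqref{eq-neck-linear}.

Let $\Pi$ be the projection on the modes $|n|=1$, and define
$$\phi_0=\sum_{|n|\geq2}\big(f_n^+e^{|n|(y-S)}-f_n^-e^{-|n|(y+S)}\big)e^{in\theta}
+\frac\tau2\Big(\sinh y+\frac y{\cosh y}\Big)\Pi(f^++f^-).$$
We have $\|\phi_0\|_*=O(\tau)$ and $\mathcal J\phi_0=O(\tau^2)$. Moreover $\phi_0$ satisfies the
conditions on the unit circle up to $O(\tau^2S)$, and the linear conditions at $y=0$ exactly, with
$\phi_{\rm av}=0$. By \eqref{eq-neck-linear} and the contraction principle, the nonlinear problem
has a solution with
$$\|\phi-\phi_0\|_*=O(\tau^2).$$
It is locally unique, so it is equivariant under $z\mapsto-z$.

Differentiating the fixed point equation gives the same bound for the derivative of $\phi-\phi_0$
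with respect to $f$. To differentiate with respect to $\log\tau$, identify the cylinders for nearby
values of $S$ by diffeomorphisms which are the identity for $|y|\leq2$ and translations for
$|y|\geq3$. The derivative of $\mathcal J$ is then a second order operator supported in
$2\leq|y|\leq3$, plus a potential which is $O(\cosh^{-2}y)$. It is bounded from $\|\cdot\|_*$ to
$C^{0,\alpha}$. The derivatives of $\mathcal Q$, of $\phi_0$, of $\mathcal J\phi_0$ and of the
boundary errors obey the same bounds as these quantities. So the derivative of $\phi-\phi_0$ is
again $O(\tau^2)$.

Point 1 of the lemma follows from the boundary conditions, after a vertical translation. Point 2 is
conservation of the vertical flux. Near $y=\pm S$ we have $\phi=\phi_0+O(\tau)$ in $C^{2,\alpha}$.
So \eqref{eq-g} gives
$$J=2S+O(\tau),\qquad\nu^\pm=\pm1+\Lambda(f^\pm\pm\ell)+O(\tau),$$
with the same bounds for the derivatives of the remainders. Since $\Lambda\ell=\ell$, this is
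point 3.

Finally we use the estimate $\|\phi\|_*\leq C\tau$. Before scaling, the part $|y|\leq3$ is
$C^2$-close to the catenoid, which gives point 4. The parts $\pm y\geq1$ are graphs. They lie on
opposite sides of the plane of the waist, because $\tau\cosh y/|y|\to0$ uniformly on
$1\leq|y|\leq S$ as $\tau\to0$. Hence the annulus is embedded, with interior in the cylinder
$|z|<1$.\cqfd

\end{document}
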